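\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theo]{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\til}{\widetilde}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\kv}{\omega_{\rm KV}}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Scattering determinants, torsion and Ruelle zeta function]{Scattering determinants on forms, Reidemeister torsion and Ruelle zeta function in infinite volume}
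\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J52, Secondary 11M36, 37C30, 57Q10}

\begin{abstract}
Let $\Gamma$ be a convex co-compact group of isometries of a real hyperbolic space of any dimension, and let $\rho$ be a unitary representation of $\Gamma$. We compare the Ruelle zeta function $\zeta(s)$ at $s=0$ with the Reidemeister torsion $\tau$. If $\rho$ is acyclic and finitely many explicit values of Selberg zeta functions are finite and non-zero, we prove Fried's formula $\zeta(0)=\tau^2$. For general $\rho$, we bound the orders of the Selberg factors of $\zeta$ from below in terms of the Betti numbers $b_p$. When these bounds are attained, $\zeta$ has order $\sum(-1)^{p+1}p\,b_p$ at $0$, and its leading coefficient is $\tau^2$ times an alternating product of regulators. They are always attained for non-elementary groups with critical exponent less than $1$. In the remaining cases, the regulators are replaced by determinants of finite matrices depending on $s$. The proof writes each Selberg factor as the Kontsevich-Vishik determinant of a scattering operator on forms, and shows that the alternating product of these determinants telescopes to the analytic torsion of a conformal boundary.
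\end{abstract}
\maketitle

\section{Introduction}

The Ruelle zeta function of a hyperbolic manifold is a product over its closed geodesics, and the point $s=0$ lies outside its domain of convergence. Fried \cite{Fr1} discovered that the value there is topological: on a closed oriented hyperbolic manifold of odd dimension with an acyclic orthogonal twist, it is the square of the Reidemeister torsion. He asked for which other flows such a formula holds \cite{Fr3}, and this question is now known as Fried's conjecture. It is settled for closed locally symmetric spaces \cite{MS,Sh}, and Park \cite{Pa} obtained a version with analytic torsion for hyperbolic manifolds with cusps. For Anosov flows, the results of S\'anchez-Morgado \cite{SM} and Dang-Guillarmou-Rivi\`ere-Shen \cite{DGRS} rely on the absence of resonances at $0$. In variable curvature, the unrestricted statement has been disproved by Becker and Lawton \cite{BL}.

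In infinite volume, the natural class is that of convex co-compact manifolds. Fried's proof does not carry over. It identifies the factors of the zeta function with determinants of Hodge Laplacians, but here these Laplacians have continuous spectrum of infinite multiplicity, and half of the factors must be evaluated on the non-physical sheet. For surfaces, the behaviour at $0$ was studied by Guillarmou-Guillop\'e \cite{GG} and Hadfield \cite{Ha}. In higher dimension, the divisor of the scalar Selberg zeta function is known from Patterson-Perry \cite{PP} and Bunke-Olbrich \cite{BO1}. Recently Lee \cite{Lee} has used Selberg zeta functions to study a regularized analytic torsion in odd dimension. We know of no formula in terms of Reidemeister torsion for convex co-compact manifolds of arbitrary dimension.

We prove such a formula using an idea of Guillarmou \cite{Gu}. He showed that on an odd dimensional conformal boundary, the scalar scattering operator has a \emph{regular parity}. Its Kontsevich-Vishik determinant is then free of anomalies, and it appears in a functional equation for the Selberg zeta function. We extend this to differential forms and use the absence of multiplicative anomaly to cancel the non-local parts of the determinants in consecutive degrees. What remains is the analytic torsion of the boundary. The parity of the dimension is no restriction, since the Ruelle zeta function does not change when the group acts on a larger hyperbolic space. This embedding trick is taken from \cite{BO1}.\\

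We need some definitions to state the results. Let $\Gamma\subset SO_0(n_0+1,1)$ be torsion free and convex co-compact, with critical exponent $\delta\leq n_0$, and let $X_0=\Gamma\backslash\hh^{n_0+1}$. Let $\rho:\Gamma\to U(V)$ be a unitary representation of dimension $r$. Each $\gamma\neq 1$ is conjugate to a map $x\mapsto e^{\ell(\gamma)}u_\gamma x$ of $\rr^{n_0}$, with $\ell(\gamma)>0$ and $u_\gamma\in SO(n_0)$. It is a positive power of a primitive element $\gamma_0$, which generates its centralizer. The Ruelle and Selberg zeta functions are
\begin{gather}
\zeta(s)=\prod_{[\gamma_0]}\det\big(1-\rho(\gamma_0)e^{-s\ell(\gamma_0)}\big),\notag\\
Z^0_p(\la)=\exp\Big(-\sum_{[\gamma]\neq 1}\frac{\ell(\gamma_0)}{\ell(\gamma)}\,
\frac{\tr\rho(\gamma)\,\tr\Lambda^pu_\gamma}{\det(1-e^{-\ell(\gamma)}u_\gamma)}\,e^{-\la\ell(\gamma)}\Big),\label{selberg}
\end{gather}
where $[\gamma]$ denotes a conjugacy class. They converge when the real part of the variable exceeds $\delta$, and they extend meromorphically to $\cc$ (see \cite{Fr2,PP} and \cite[Th.~4]{DG}).

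Let $\chi$ be the Euler characteristic of $X_0$ and let $b_p=\dim H^p(\Gamma,\rho)$. Given bases $\mathbf h$ of the spaces $H^p(\Gamma,\rho)$, we normalize the Reidemeister torsion of the compact manifold $\bar X_0$ with interior $X_0$ by
\begin{equation}\label{deftau}
\tau(\mathbf h)=\prod_p\Big(\frac{\det{}'(\pl_p^*\pl_p)}{{\rm Gram}_p(\mathbf h)}\Big)^{(-1)^p/2}.
\end{equation}
Here $\pl_p$ is the twisted coboundary on the $p$-cochains of a triangulation, and ${\rm Gram}_p$ is the Gram determinant of the harmonic cochains representing the basis. For a circle with holonomy $e^{i\theta}\neq1$, this gives $\tau=|1-e^{i\theta}|$.

\begin{theo}\label{fried}
Assume that $H^*(\Gamma,\rho)=0$ and that $Z^0_q(j)$ is finite and non-zero for all integers $0\leq q\leq j\leq\delta$. Then $\zeta$ is holomorphic at $0$ and
\[\zeta(0)=\tau^2.\]
\end{theo}

Acyclicity forces $\chi=0$, so for most groups one has to allow cohomology. Fix $m\geq n_0+2$, set $n=2m+1$, and let $\Gamma$ act on $\hh^{n+1}$ through the standard inclusion. The quotient $X=\Gamma\backslash\hh^{n+1}$ is the interior of a compact manifold $\bar X$. Its boundary $M$ is conformally flat, of odd dimension, and satisfies $H^p(M,\rho)=H^p(\Gamma,\rho)$ for $p\leq m$. Let $Z_p$ be the functions \eqref{selberg} for $X$, so that $u_\gamma$ is replaced by $u_\gamma\oplus 1\in SO(n)$. The identity $\det(1-tu)=\sum(-t)^p\tr\Lambda^pu$ and the equality $Z_{n-p}=Z_p$ give
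\begin{equation}\label{factor}
\zeta(s)=\prod_{p=0}^m\Big(\frac{Z_p(p+s)}{Z_p(n-p+s)}\Big)^{(-1)^p},\qquad
Z_p(\la)=\prod_{q\leq p}\,\prod_{\alpha\in\nn_0^{n-n_0}}Z^0_q(\la+|\alpha|)^{\binom{n-n_0}{p-q}},
\end{equation}
where $Z^0_q=1$ for $q>n_0$.

Once a metric is chosen in the conformal class of $M$, there is a scattering operator $S_p(\la)$ of order $2\la-n$ on the twisted $p$-forms of $M$; it is constructed in Section \ref{sec3}. We set
\begin{equation}\label{defLQ}
A_p(s)=S_p(n-p-s),\qquad L_p=A_p(0),\qquad Q_p=(n-2p)A_p'(0).
\end{equation}
These operators satisfy $L_pd=0$ and $d^*Q_pd=L_{p-1}$. They are non-local, odd dimensional analogues of the Branson-Gover operators \cite{BG,AG}, and $Q_01$ is a multiple of the $Q$-curvature of Fefferman-Graham \cite{FG}. If each class in $H^p(M,\rho)$ has a unique representative $\varphi$ with $d^*Q_p\varphi=0$, we define a Hermitian form on $H^p(\Gamma,\rho)$ by
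\[q_p([\varphi],[\varphi])=c_p^{-1}\cjg Q_p\varphi,\varphi\cjd_{L^2(M)},\qquad c_p=(2\pi)^{m+1}(n-2p)!!\,.\]
It does not depend on the metric in the conformal class. Its determinant in the basis $\mathbf h$ is the \emph{regulator} $R_p(\mathbf h)$. Finally, let
\[\beta_p=\sum_{j>p}(-1)^{j-p-1}b_j,\qquad \nu=\sum_p(-1)^p\beta_p=\sum_j(-1)^{j+1}j\,b_j.\]

\begin{theo}\label{main}
For $0\leq p\leq m$ one has $\ord_{\la=p}Z_p\geq\beta_p$, with equality if $p>\delta$. If equality holds for all $p$, then the forms $q_p$ are defined and non-degenerate, and
\[\zeta(s)=s^\nu\,\tau(\mathbf h)^2\prod_{p}R_p(\mathbf h)^{(-1)^p}\,\big(1+O(s)\big),\qquad s\to0.\]
In degree zero, $q_0(v,v)=\chi|v|^2$ for every $\Gamma$-invariant vector $v\in V$.
\end{theo}

By the second formula in \eqref{factor}, Theorem \ref{fried} is the acyclic case of Theorem \ref{main}. For small limit sets no hypothesis is needed.

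\begin{cor}\label{small}
If $\Gamma$ is non-elementary and $\delta<1$, then for every unitary $\rho$ the form $q_1$ is positive definite and
\[\zeta(s)=s^{b_1}\,\tau(\mathbf h)^2\,\frac{R_0(\mathbf h)}{R_1(\mathbf h)}\,\big(1+O(s)\big),\qquad R_0(\mathbf h)\neq0.\]
\end{cor}

\begin{remark}
The hypothesis of Theorem \ref{main} cannot be dropped. For an infinite cyclic group and trivial $\rho$, we have $\zeta(s)=(1-e^{-s\ell})^2$ while $\nu=1$. We do not know whether the hypothesis of Theorem \ref{fried} can be dropped, as it can for closed manifolds. Theorem \ref{general} below holds with no hypothesis, and expresses any failure of these formulae through finite Hermitian matrices built on the cohomology and on the kernels of the $L_p$ on coexact forms.
\end{remark}

The link between closed geodesics and the boundary is the following functional equation. Here $J_p(\la)$ is the scattering operator of $\hh^{n+1}$ itself, and $\det$ is the Kontsevich-Vishik determinant.

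\begin{theo}\label{funct}
For $0\leq p\leq m$ and $n/2<\la<n-p$,
\[\frac{Z_p(n-\la)}{Z_p(\la)}=\frac{\det S_p(\la)}{(\det J_p(\la))^{r\chi}}.\]
\end{theo}

For $p=0$ and trivial $\rho$, this is \cite[Th.~1.3]{Gu}; see \cite{BO3,GMP} for related results with bundles. The proof in \cite{Gu} passes through a renormalized trace on $X$. Since $\delta<n/2$ here, we can work entirely on the boundary and unfold the Kontsevich-Vishik trace over conjugacy classes, as in the Selberg trace formula.\\

Section \ref{sec2} collects the facts we need about traces, determinants and torsion. In Section \ref{sec3} we construct $S_p(\la)$ and prove the functional equation, with an integral of $Q$-curvature in place of $\chi$. In Section \ref{sec4} we let $\la$ tend to $n-p$, identify this integral, and prove the results above.\\

\textbf{Notations}: $\tr$ is the trace of a matrix, $\Tr$ the trace of a trace class operator and $\TR$ the Kontsevich-Vishik trace. We write $\det_{\rm Fr}$ for the Fredholm determinant and $\det'$ for a determinant with the zero eigenvalues removed. Zeros have positive order.

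\section{The KV-Trace and determinants with regular parity}\label{sec2}

In this section, operators act on a Hermitian bundle over a closed manifold $M$ of odd dimension $n=2m+1$.

\subsection{Regular parity}
Consider pseudo-differential operators of order $a\in\cc$ with local symbol $\sigma\sim\sum_{j\geq0}\sigma_{a-j}$, where $\sigma_{a-j}$ is a polynomial in $\log|\xi|$ of bounded degree whose coefficients are homogeneous of degree $a-j$. The operator is \emph{classical} if no logarithm occurs. It has \emph{regular parity} if
\[\sigma_{a-j}(x,-\xi)=(-1)^j\sigma_{a-j}(x,\xi)\quad\textrm{for all }j.\]
This property is preserved by composition and adjoints, by inverses and complex powers of classical elliptic operators, and by differentiation in a parameter.

If $B$ has order $0$ and regular parity, then $\sigma_{-n}$ is odd in $\xi$. Therefore the finite part
\[\kv(B)=(2\pi)^{-n}\Big({\rm FP}_{R\to\infty}\int_{|\xi|<R}\tr\sigma(x,\xi)\,d\xi\Big)|dx|\]
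is a density, natural under diffeomorphisms and bundle isomorphisms. It vanishes for multiplication operators, and for smoothing operators it is the trace of the kernel on the diagonal. The KV-Trace is $\TR B=\int_M\kv(B)$. We use the following properties, for which we refer to \cite[Sec.~2]{Gu} and, for bundles, to \cite{KV,Le,PS}.
\begin{itemize}
\item $\TR(AB)=\TR(BA)$ if $A$ and $B$ have regular parity and opposite orders.
\item If $A>0$ is classical and elliptic, with positive order and regular parity, then $\Tr(BA^{-z})$ extends holomorphically to $z=0$ with value $\TR B$.
\item $\TR B(\la)$ is holomorphic for a holomorphic family $B(\la)$ of order $0$ with regular parity.
\end{itemize}

\subsection{Determinants}
Let $\mc P$ be the set of self-adjoint classical operators of positive order, with regular parity and positive definite principal symbol. An operator $A\in\mc P$ has a finite number $N_-$ of negative eigenvalues. We set
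\[\det A=(-1)^{N_-}\exp\big(-\pl_z\Tr|A|^{-z}|_{z=0}\big)\]
if $A$ is invertible, and $\det A=0$ otherwise. If $A$ is invertible and $F$ is self-adjoint, smoothing and of finite rank, then by \cite[Prop.~6.4]{KV}
\begin{equation}\label{finiterank}
\det(A+F)=\det A\cdot{\det}_{\rm Fr}(1+A^{-1}F).
\end{equation}
The next lemma is the form in which we use \cite[Sec.~4.1]{Gu}.

\begin{lem}\label{variation}
(i) If $A_t\in\mc P$ is a smooth family of invertible operators, whose order may depend on $t$, then $\pl_t\log|\det A_t|=\TR(A_t'A_t^{-1})$.

(ii) The determinant is real analytic along any analytic family in $\mc P$.

(iii) Let $C_t$, $t\in[0,1]$, be a smooth commuting family of positive invertible elliptic classical operators with regular parity and $C_0=1$. If $C_tAC_t\in\mc P$ for all $t$, then
\[\det(C_1AC_1)=\det A\cdot\exp\Big(2\int_0^1\TR(C_t'C_t^{-1})\,dt\Big).\]
\end{lem}
\textsl{Proof}: For $\Re z\gg0$ we have $\pl_t\Tr|A_t|^{-z}=-z\Tr(A_t'A_t^{-1}|A_t|^{-z})$. The last trace extends holomorphically to $z=0$ with value $\TR(A_t'A_t^{-1})$, which gives (i). For (ii), near a given parameter add the projector onto the kernel, then use (i) and \eqref{finiterank}. If $A$ is invertible, (iii) follows from (i) and cyclicity. Otherwise both sides vanish.
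\qed

\subsection{Hodge decomposition and torsion}
Assume that $M$ is oriented and Riemannian, and consider $p$-forms with values in a flat unitary bundle. Let $\Pi_H$ and $\Pi$ be the orthogonal projectors onto harmonic and closed forms. Then $\Pi^\perp=1-\Pi$ projects onto coexact forms. We set
\[D=(\Delta_p+\Pi_H)^{1/2}.\]
The operators $D$ and $\Pi=dd^*D^{-2}+\Pi_H$ commute and have regular parity. The map $dD^{-1}$ is unitary from coexact $(p-1)$-forms onto exact $p$-forms, and it intertwines the operators $D$. Since $\TR 1=0$, the numbers $t_p=\TR\Pi$ satisfy $t_p=b_p(M)-t_{p-1}$. Hence
\begin{equation}\label{traces}
t_p=\sum_{j\leq p}(-1)^{p-j}b_j(M),\qquad\textrm{and also}\quad 2\TR\log D=\log{\det}'\Delta_p.
\end{equation}
Let $T_p$ be the zeta regularized determinant of $d^*d$ on coexact $p$-forms, with $T_{-1}=1$. Then $\det'\Delta_p=T_pT_{p-1}$ and $T_{n-1-p}=T_p$. The analytic torsion is
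\begin{equation}\label{RS}
T(M)=\prod_{p=0}^{n-1}T_p^{(-1)^p/2}=T_m^{(-1)^m/2}\prod_{p=0}^m({\det}'\Delta_p)^{(-1)^p(m-p)}.
\end{equation}
By the theorem of Cheeger and M\"uller \cite{Ch,Mu}, $T(M)$ equals the torsion \eqref{deftau} of $M$ for $L^2$-orthonormal bases of harmonic forms. For instance $T(S^n)=\vol(S^n)$.

\begin{lem}\label{boundary}
Let $M=\pl\bar X$ be as in the introduction. For $p\leq m$, restriction identifies $H^p(\Gamma,\rho)$ with $H^p(M,\rho)$. If $G_p$ is the $L^2(M)$ Gram determinant of the harmonic forms representing the basis $\mathbf h$ in degree $p$, then
\[T(M)=\tau(\mathbf h)^2\prod_{p=0}^mG_p^{(-1)^p}.\]
\end{lem}
\textsl{Proof}: Up to rounding corners, $\bar X$ is the product of $\bar X_0$ with a ball, so it has the same cohomology and torsion. We have $H^j(\bar X)=0$ for $j>m$, and by duality $H^j(\bar X,M)=0$ for $j\leq m+1$. The long exact sequence of the pair therefore consists of the isomorphisms
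\[H^p(\bar X)\to H^p(M),\qquad H^{n-p}(M)\to H^{n+1-p}(\bar X,M),\qquad p\leq m.\]
Equip the last two spaces with the bases Poincar\'e dual to $\mathbf h$. These isomorphisms then match the bases up to sign, and multiplicativity of torsion \cite{Mi} gives $\tau(\bar X)=\tau(\bar X,M)\tau(M)$. As $\dim X$ is even, the duality theorem for torsion \cite{Tu} gives $\tau(\bar X,M)=\tau(\bar X)^{-1}$. Thus $\tau(M)=\tau(\mathbf h)^2$ in these bases. The $L^2$ Gram determinant in degree $n-p$ is $G_p^{-1}$, and the Cheeger-M\"uller theorem gives the result.
\qed

\section{The functional equation on forms}\label{sec3}

\subsection{Intertwining operators}
Let $g_0$ be the round metric on $S^n$, with volume density $dv_0$. For $g\in G=SO_0(n+1,1)$, let $|g'|$ be the conformal factor. The group acts on $p$-forms by
\[\pi_\la(g^{-1})f=|g'|^{\la-p}g^*f.\]
For a conformal metric $e^{2w}g_0$, a form $\varphi$ represents the vector $e^{(\la-p)w}\varphi$ of $\pi_\la$.

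In the Euclidean metric of a stereographic chart, the Knapp-Stein operator from $\pi_{n-\la}$ to $\pi_\la$ is convolution with $|x|^{-2\la}\Lambda^p(1-2xx^t/|x|^2)$, see \cite{KS}. Let $e(\xi)$ be the projector $|\xi|^{-2}\xi\wedge\iota_\xi$. The Fourier transform of the kernel is (see e.g.\ \cite{FO})
\[\pi^{n/2}2^{n-2\la}\frac{\Gamma(n/2-\la)}{\Gamma(\la+1)}|\xi|^{2\la-n}\big(\la-p+(n-2\la)e(\xi)\big).\]
We let $J_p(\la)$ be the multiple of this operator whose Fourier multiplier is
\begin{equation}\label{multiplier}
|\xi|^{2\la-n}\mu_\la(\xi),\qquad \mu_\la=1-e+\frac{n-\la-p}{\la-p}\,e.
\end{equation}
On $S^n$, this is a family of classical operators of order $2\la-n$. It is holomorphic in $\Re\la>0$, except for a simple pole at $\la=p$, and it has regular parity because \eqref{multiplier} is even in $\xi$. It is symmetric for real $\la$ and satisfies
\[J_p(\la)\pi_{n-\la}(g)=\pi_\la(g)J_p(\la),\qquad J_p(\la)J_p(n-\la)=1,\qquad J_p(n/2)=1.\]
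On spherical harmonics of degree $l$, the operator $J_0(\la)$ equals $\Gamma(l+\la)/\Gamma(l+n-\la)$.

Set $P=J_0(n)$. Its kernel consists of the constants. As $n$ is odd, its Schwartz kernel off the diagonal is a non-zero multiple of $|x-y|^{-2n}$. We have $J_0(n-s)|g'|^s=|g'|^{n-s}\Gamma(n-s)/\Gamma(s)$, and differentiating at $s=0$ gives
\begin{equation}\label{Qsphere}
P\log|g'|=(n-1)!\,(|g'|^n-1).
\end{equation}

\subsection{Scattering operator}
Let $\Omega\subset S^n$ be the domain of discontinuity of $\Gamma$. It has full measure and $M=\Gamma\backslash\Omega$. Let $\mc F\Subset\Omega$ be a fundamental domain. A metric in the conformal class of $M$ lifts to $e^{2w}g_0$, where $w\in C^\infty(\Omega)$ satisfies $w\circ\gamma+\log|\gamma'|=w$. On compact subsets of $\Omega$, the derivatives of $\log|\gamma'|$ are bounded uniformly in $\gamma$, and $\sum_\gamma|\gamma'|^a$ converges for $a>\delta$. It follows that $w$ is proper and bounded below, and that
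\begin{equation}\label{integrable}
|dw|_{g_0}\leq Ce^w,\qquad e^{aw}\in L^1(S^n)\ \textrm{ for }a<n-\delta.
\end{equation}
In particular $w\in L^q(S^n)$ for every $q<\infty$.

A twisted $p$-form $\varphi$ on $M$ lifts to a $V$-valued form $\til\varphi$ on $\Omega$, with $|\til\varphi|_{g_0}\leq Ce^{pw}$. The form $i_\la\varphi=e^{(\la-p)w}\til\varphi$ is invariant under $\pi_\la\otimes\rho$, and it lies in $L^1(S^n)$ if $\Re\la<n-\delta$. For $\Re\la>\delta$ and $\la\neq p$, we define $S_p(\la)$ as in \cite{BO2} by
\begin{equation}\label{defS}
i_\la S_p(\la)\varphi=\big(J_p(\la)\,i_{n-\la}\varphi\big)|_\Omega.
\end{equation}

\begin{lem}\label{scat}
Let $p\leq m$. The family $S_p(\la)$ is holomorphic in $\Re\la>\delta$, apart from a possible simple pole at $p$. It is classical of order $2\la-n$, with regular parity and principal symbol \eqref{multiplier}. It is symmetric for real $\la$, and $S_p(n/2)=1$. In the strip $\delta<\Re\la<n-\delta$ one has $S_p(\la)S_p(n-\la)=1$.
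\end{lem}
\textsl{Proof}: The kernel of $S_p(\la)$ is the sum over $\gamma\in\Gamma$ of the twisted translates of the kernel of $e^{(p-\la)w}J_p(\la)e^{(n-\la-p)w}$. Locally, all terms but one are smooth and are $O(|\gamma'|^{\Re\la})$ together with their derivatives. This gives all the assertions except the last.

Let $\Re\la=n/2$. Since $\delta<n/2$, \eqref{integrable} shows that $f=i_\la\varphi$ lies in $L^q$ for some $q>1$. The operator $J_p(n-\la)$ has imaginary order, so it is bounded on $L^q$. Hence $J_p(n-\la)f=i_{n-\la}S_p(n-\la)\varphi$ holds on all of $S^n$, and not only on $\Omega$. Applying $J_p(\la)$ gives the last assertion on this line, and analytic continuation gives it in the strip.
\qed

\subsection{The main computation}
Define the real number
\begin{equation}\label{defq}
\mc Q=\frac{1}{(n-1)!\vol(S^n)}\int_{\mc F}\big((n-1)!+Pw\big)\,dv_0.
\end{equation}
It depends neither on $p$ nor on $\rho$.

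\begin{prop}\label{trace}
For $p\leq m$ and $\Re\la=n/2$,
\[\TR\big(S_p'(\la)S_p(\la)^{-1}\big)=r\mc Q\,\TR\big(J_p'(\la)J_p(\la)^{-1}\big)-\frac{Z_p'}{Z_p}(\la)-\frac{Z_p'}{Z_p}(n-\la).\]
\end{prop}
\textsl{Proof}: Write $J=J_p(\la)$. Differentiating \eqref{defS} and arguing as in Lemma \ref{scat}, we get
\[i_\la S_p'(\la)S_p(\la)^{-1}\varphi=(B_w\,i_\la\varphi)|_\Omega,\qquad B_w=J'J^{-1}-w-JwJ^{-1}.\]
Differentiating the intertwining relation in $\la$ gives
\begin{equation}\label{covar}
\pi_\la(g^{-1})B_w\pi_\la(g)=B_{w\circ g+\log|g'|},\qquad g\in G.
\end{equation}
In particular $B_w$ commutes with $\pi_\la(\Gamma)$.\\

\emph{Step 1: unfolding.} Take balls $U\Subset U'\Subset\Omega$ such that the translates of $U'$ are disjoint. Write $w=w_1+w_2$, with $w_1\in C_0^\infty(U')$ and $w_2=0$ near $\bar U$. Then $B_{w_1}$ is a pseudo-differential operator on $S^n$. For $x$ near $\bar U$, the kernel of $Jw_2J^{-1}$, as a function of $y$, is obtained by applying the transpose of $J^{-1}$ to $w_2J(x,\cdot)$. It is smooth for $y\in\Omega$, and it is a smooth function of $x$ with values in $L^{q}(S^n)$ for every $1<q<\infty$. By Sobolev embedding in $x$, the function $y\mapsto\sup_{x\in U}|B_w(x,y)|$ lies in $L^q(S^n\setminus U')$ for all such $q$. H\"older's inequality and \eqref{integrable} now give
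\[\sum_{\gamma\neq1}\int_U|\gamma'(y)|^{n/2}\sup_{x\in U}|B_w(x,\gamma y)|\,dv_0(y)\leq C\int_{S^n\setminus U'}e^{nw/2}\sup_{x\in U}|B_w(x,\cdot)|\,dv_0<\infty.\]
If $\varphi$ is supported in the image of $U$, then $i_\la\varphi=\sum_\gamma\rho(\gamma)\pi_\la(\gamma)f_0$ with $f_0$ supported in $U$. The estimate allows us to restrict the sum of the kernels with $\gamma\neq1$ to the diagonal and to integrate it term by term.

Let $\theta_\gamma$ be the density $\tr(B_w\pi_\la(\gamma))(x,x)$ on $\Omega$. By \eqref{covar}, $g_*\theta_\gamma=\theta_{g\gamma g^{-1}}$ for $g\in\Gamma$. Grouping the terms by conjugacy class, we obtain
\begin{equation}\label{unfold}
\TR\big(S_p'S_p^{-1}\big)=r\int_{\mc F}\kv(B_w)+\sum_{[\gamma]\neq1}\tr\rho(\gamma)\int_{\cjg\gamma_0\cjd\backslash\Omega}\theta_\gamma.
\end{equation}

\emph{Step 2: the identity term.} The map $\phi\mapsto\kv(J\phi J^{-1})$ from smooth functions to densities is $G$-equivariant, and so is $\phi\mapsto P\phi\,dv_0$. Off the diagonal, the first map has kernel $\tr J(x,y)J^{-1}(y,x)$, which is a multiple of $|x-y|^{-2n}$. Hence, for some $\kappa=\kappa(p,\la)$, the map $\phi\mapsto\kv(J\phi J^{-1})-\kappa P\phi\,dv_0$ is local, and so it is a differential operator. In a stereographic chart, equivariance shows that its symbol is a rotation invariant polynomial, homogeneous of the odd degree $n$. It therefore vanishes.

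By rotation invariance, $\kv(J'J^{-1})=a\,dv_0$ for a constant $a$. Splitting $w=w_1+w_2$ as above, we get $\kv(B_w)=(a-\kappa Pw)\,dv_0$ on $\Omega$. Apply this formula to the function $\log|g'|$. By \eqref{covar} the result is $a|g'|^ndv_0$, so \eqref{Qsphere} gives $a=-\kappa(n-1)!$. Consequently
\[\int_{\mc F}\kv(B_w)=\mc Q\,a\vol(S^n)=\mc Q\,\TR(J'J^{-1}).\]

\emph{Step 3: reduction to a cylinder.} Fix $\gamma\neq1$ and send its fixed points to $0$ and $\infty$. Their complement is the cylinder $Y=\rr_t\times S^{n-1}$, with $t=\log|x|$. Write its product metric as $e^{2w_\gamma}g_0$. The function $\phi=w-w_\gamma$ is invariant under $\gamma_0$, and it is square integrable on the compact manifold $H=\cjg\gamma_0\cjd\backslash Y$. We claim that replacing $w$ by $w_\gamma$ does not change the integral of $\theta_\gamma$.

In the product metric, $\pi_\la(\gamma)$ is the action of an isometry, which we also denote by $\gamma$. The operator $J$ becomes an operator $\mc J$ commuting with $\gamma_0$. Off the diagonal, the kernels of $\mc J^{\pm1}$ and their derivatives are $O(e^{-n|t-t'|/2})$. Since $\gamma$ has no fixed point in $Y$, multiplication by $\phi$ does not contribute to $\theta_\gamma$. The contribution of $\mc J\phi\mc J^{-1}$ is
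\[\mc K\phi(x)=\int_Yk(x,y)\phi(y)\,dy,\qquad k(x,y)=\tr\big[\mc J(x,y)\,(\mc J^{-1}\gamma)(y,x)\big].\]
The two factors of $k$ are singular on the disjoint sets $\{y=x\}$ and $\{y=\gamma x\}$. Thus $\mc K$ descends to a pseudo-differential operator of order at most $0$ on $H$, and it is bounded on $L^2(H)$. Its transpose annihilates the constants, because
\[\int_Yk(x,y)\,dx=\tr(\mc J^{-1}\gamma\mc J)(y,y)\]
and the kernel of $\mc J^{-1}\gamma\mc J=\gamma$ vanishes near the diagonal. Hence $\int_H\mc K\phi=0$, which proves the claim.\\

\emph{Step 4: the cylinder.} In the product metric, $B_{w_\gamma}$ becomes $\mc J'\mc J^{-1}$. This is convolution in $t$ with operators $b(t)$ on $L^2(S^{n-1})\otimes\Lambda^p\cc^n$, which commute with $SO(n)$ and are smoothing for $t\neq0$. The integral to be computed is $\ell(\gamma_0)\Tr(b(-\ell(\gamma))u_\gamma)$.

Let $\mc H_l$ be the space of spherical harmonics of degree $l$ on $S^{n-1}$. For $f\in\mc H_l\otimes\Lambda^p\cc^n$ and $\Re z=n/2$, the Fourier transform of $|x|^{-z}f$ is $|\xi|^{z-n}F(z)f$, where
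\[F(z)=i^{-l}\pi^{n/2}2^{n-z}\,\frac{\Gamma((l+n-z)/2)}{\Gamma((l+z)/2)}.\]
By \eqref{multiplier}, $\mc J$ therefore acts at frequency $e^{-i\eta t}$ by
\[j(\eta)=F(\la+i\eta)^{-1}\,\mu_\la\,F(n-\la+i\eta).\]
The $SO(n)$-isotypic components are finite dimensional, and the three factors commute with $u_\gamma$. On each component, $\tr(u_\gamma\,\pl_\la j\,j^{-1})$ is thus the sum of the corresponding traces for the three factors. The term coming from $\mu_\la$ does not depend on $\eta$, so it contributes only at $t=0$. With $\psi=\Gamma'/\Gamma$, the other two logarithmic derivatives add up on $\mc H_l\otimes\Lambda^p\cc^n$ to
\[2\log2+\frac12\sum_\pm\Big[\psi\Big(\frac{l+\la\pm i\eta}{2}\Big)+\psi\Big(\frac{l+n-\la\pm i\eta}{2}\Big)\Big].\]
By the partial fraction expansion of $\psi$, the inverse Fourier transform of this function at $t\neq0$ is
\[-\big(e^{-\la|t|}+e^{-(n-\la)|t|}\big)\sum_{k\geq0}e^{-(l+2k)|t|}.\]
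Decomposing polynomials into harmonic ones gives $\sum_{l,k}\tr(u|_{\mc H_l})\,x^{l+2k}=\det(1-xu)^{-1}$. Summing over the isotypic components, we find
\[\int_{\cjg\gamma_0\cjd\backslash\Omega}\theta_\gamma=-\ell(\gamma_0)\,\tr\Lambda^pu_\gamma\,\frac{e^{-\la\ell(\gamma)}+e^{-(n-\la)\ell(\gamma)}}{\det(1-e^{-\ell(\gamma)}u_\gamma)}.\]
We insert this and Step 2 in \eqref{unfold} and compare with \eqref{selberg}.
\qed

\begin{cor}\label{functq}
For $p\leq m$ and $n/2<\la<n-p$, we have $\det J_p(\la)>0$ and
\[\det S_p(\la)=(\det J_p(\la))^{r\mc Q}\,\frac{Z_p(n-\la)}{Z_p(\la)}.\]
\end{cor}
\textsl{Proof}: On this interval $\mu_\la>0$, so $S_p(\la)$ and $J_p(\la)$ belong to $\mc P$ and their determinants are real analytic. By Lemma \ref{variation}(iii), $\det S_p(\la)=\det(DS_p(\la)D)/\det D^2$, which tends to $1$ as $\la\to n/2$. The same holds for $J_p(\la)$. The latter is invertible on the whole interval, so its determinant is positive.

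The identity of Proposition \ref{trace} extends to a complex neighbourhood of $n/2$. Integrating it with Lemma \ref{variation}(i) gives the formula near $n/2$, and analytic continuation gives it on the interval.
\qed

\section{Applications to the Ruelle zeta function}\label{sec4}

\subsection{The operators $L_p$ and $Q_p$}
By \eqref{defLQ} and \eqref{defS},
\begin{equation}\label{lift}
e^{(n-2p)w}\,\til{A_p(s)\varphi}=e^{sw}J_p(n-p-s)\,e^{sw}\til\varphi\quad\textrm{ on }\Omega.
\end{equation}
For $p\leq m$, we also have
\begin{equation}\label{current}
d\til\varphi=\til{d\varphi}\quad\textrm{ as currents on }S^n.
\end{equation}
Indeed, cut off $\til\varphi$ by a fixed function of $w-R$. By \eqref{integrable}, the error term has $L^1$ norm at most $C\int_{w\geq R}e^{(p+1)w}dv_0$. This tends to $0$ as $R\to\infty$, since $m+1<n-\delta$.

\begin{lem}\label{LQ}
For $p\leq m$, the operator $L_p$ annihilates closed forms. For $1\leq p\leq m$, one has $d^*Q_pd=L_{p-1}$.
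\end{lem}
\textsl{Proof}: Let $L_p^0$ and $Q_p^0$ be the operators \eqref{defLQ} on the round sphere. The multiplier of $J_p(n-p-s)$ is
\[|\xi|^{n-2p-2s}\Big(1-e+\frac{s}{n-2p-s}\,e\Big).\]
In the Euclidean metric, this gives $L_pd=0$, $d^*L_p=0$ and $d^*Q_pd=L_{p-1}$.

The factors $e^{(n-2p)w}$ in \eqref{lift} intertwine the codifferentials of two conformal metrics. The factors $e^{sw}$ leave $L_p$ unchanged and add $(n-2p)(wL_p+L_pw)$ to $Q_p$. This term vanishes when placed between $d^*$ and $d$. Hence the three identities hold for $L_p^0$ and $Q_p^0$, and they extend to currents on $S^n$. The same computation with \eqref{current} gives $d^*Q_pd=L_{p-1}$ on $M$.

If $\varphi$ is closed, then $\til\varphi$ is a closed current on $S^n$. It is therefore exact or constant, and $L^0_p\til\varphi=0$.
\qed\\

A conformal change of the metric on $M$ multiplies both arguments of the form $\cjg A_p(s)\cdot,\cdot\cjd$ by a function $e^{s\phi}$. By the lemma, the restriction of $\cjg Q_p\cdot,\cdot\cjd$ to closed forms is unchanged. So $q_p$ is conformally invariant.

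In degree $m$, the determinant of $L_m$ can be computed.

\begin{lem}\label{middle}
The operator $L_m$ is positive definite on coexact forms, and $\det'L_m=T_m^{1/2}$.
\end{lem}
\textsl{Proof}: Let $c$ be whichever of $*d$ and $i\,{*d}$ is self-adjoint on $m$-forms. Then $c^2=d^*d$, and $c$ is invertible on coexact forms. Let $c_0$ be the same operator on $S^n$, so that $\til{c\varphi}=e^{-w}c_0\til\varphi$. The multiplier of $J_m(m+s)$ is
\[|\xi|^{2s-1}\Big(1-e+\frac{1-s}{s}\,e\Big).\]
As in Lemma \ref{LQ}, it follows that $J_m(m+s)=s^{-1}N+N_0+O(s)$ on $S^n$, with $c_0N=0=Nc_0$ and $c_0N_0c_0=L_m^0$. Hence $cS_m(m+s)$ is holomorphic at $s=0$; let $\mc G$ be its value there. By \eqref{defS} and \eqref{current}, the lift of $cS_m(m+s)c\varphi$ is
\[e^{-w}c_0\,e^{-sw}J_m(m+s)\,e^{-sw}c_0\til\varphi.\]
This tends to $e^{-w}L_m^0\til\varphi$, so $\mc Gc=L_m$. On the other hand, $S_m(m+s)A_m(s)=1$ gives $\mc GL_m=c$. The range of $L_m$ consists of coexact forms by Lemma \ref{LQ} and symmetry. Therefore
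\begin{equation}\label{LcL}
L_mc^{-1}L_m=c\quad\textrm{ on coexact forms}.
\end{equation}
For $n/2\leq\la<m+1$, the operators $D^{m+1-\la}S_m(\la)D^{m+1-\la}$ form a continuous family of invertible elements of $\mc P$ of order $1$, starting at $D$. They are therefore positive, and so $L_m\geq0$. By \eqref{LcL}, $L_m$ is injective on coexact forms.

Set $K=D^{-1/2}L_mD^{-1/2}+\Pi$ and $I=cD^{-1}+\Pi$. The operator $K$ is positive and invertible, of order $0$, with regular parity and principal symbol $1$. The operator $I$ is a unitary involution commuting with $D$, and \eqref{LcL} reads $IKI=K^{-1}$. The path $K(t)=(t+K)(1+tK)^{-1}$, $t\in[0,1]$, joins $K$ to $1$ and satisfies $IK(t)I=K(t)^{-1}$. Conjugation by $I$ thus changes the sign of $K'(t)K(t)^{-1}$, so $\Tr(K'(t)K(t)^{-1}D^{-z})=0$. By Lemma \ref{variation}(i), $\det(D^{1/2}K(t)D^{1/2})$ is constant. This gives $\det(L_m+\Pi D)=\det D$, and we cancel the part on closed forms.
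\qed

\subsection{Degeneration of the determinant}
The family $A_p(s)$ loses ellipticity at $s=0$ on exact forms. We restore it by rescaling the closed forms. Set
\[K_p=D^{p-m}L_pD^{p-m}.\]
This operator has order $1$, and $K_p+\Pi D\in\mc P$. So the kernel $E_p$ of $K_p$ on coexact forms is finite dimensional, and $k_p=\det'K_p$ is a well defined non-zero real number. We put $E_{-1}=0$ and $k_{-1}=1$.

The family $D^{p-m+s}A_p(s)D^{p-m+s}$ is holomorphic near $s=0$ and classical of constant order $1$. We can therefore write it as
\[K_p+\eps^2Y_p(s),\qquad \eps^2=\frac{s}{n-2p},\]
with $Y_p(s)$ holomorphic of order $1$. Since $K_p\Pi=0=\Pi K_p$, we have
\begin{equation}\label{closedblock}
\Pi Y_p(0)\Pi=D^{p-m}\,\Pi Q_p\Pi\,D^{p-m}.
\end{equation}
For small $s\geq0$, define
\[\hat A_p(s)=K_p+(\eps\Pi^\perp+\Pi)\,Y_p(s)\,(\eps\Pi^\perp+\Pi).\]
Its principal symbol is $|\xi|\big(1-e+\frac{n-2p}{n-2p-s}e\big)$. So it is a smooth family in $\mc P$ with parameter $\eps$, up to and including $\eps=0$. For $s>0$ we have
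\[A_p(s)=C\hat A_p(s)C,\qquad C=(\Pi^\perp+\eps\Pi)D^{m-p-s}.\]
Lemma \ref{variation}(iii) with $C_t=C^t$, together with \eqref{traces}, gives
\begin{equation}\label{rescale}
\det A_p(s)=\Big(\frac{s}{n-2p}\Big)^{t_p}({\det}'\Delta_p)^{m-p-s}\det\hat A_p(s).
\end{equation}

The operator $\hat A_p(0)$ preserves the spaces of closed and of coexact forms, and it equals $K_p$ on the latter. By \eqref{closedblock} and Lemma \ref{LQ}, its compression to exact forms is conjugate to $K_{p-1}$ through the unitary map $dD^{-1}$. Consider the finite dimensional space
\[W_p=E_p\oplus\ker\Delta_p\oplus dD^{-1}E_{p-1},\]
and write $\hat A_p(s)$ as a block matrix $(a_{ij})$ on $W_p\oplus W_p^\perp$. At $s=0$, the spectrum of $a_{22}$ is the union of the non-zero spectra of $K_p$ and $K_{p-1}$. So $a_{22}$ is invertible for small $s$, and we can define the Hermitian endomorphism
\[\mc M_p(s)=a_{11}-a_{12}a_{22}^{-1}a_{21}\quad\textrm{ of }W_p.\]
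It is continuous in $s\geq0$. By \eqref{finiterank}, $\det\hat A_p(s)=\det(1\oplus a_{22})\det\mc M_p(s)$, and the first factor tends to $k_pk_{p-1}$. With \eqref{rescale}, this proves the following.

\begin{prop}\label{degen}
For $p\leq m$, as $s\to0^+$,
\[\det A_p(s)=\Big(\frac{s}{n-2p}\Big)^{t_p}({\det}'\Delta_p)^{m-p}\,k_pk_{p-1}\,\det\mc M_p(s)\,(1+o(1)).\]
\end{prop}

In the alternating product over $p$, all the $k_p$ cancel except $k_m$, which is $T_m^{1/2}$ by Lemma \ref{middle}. Using \eqref{traces} and \eqref{RS}, we get
\begin{equation}\label{telescope}
\prod_{p=0}^m(\det A_p(s))^{(-1)^p}\sim T(M)\prod_{p=0}^m\Big[\Big(\frac{s^{m+1-p}}{(n-2p)!!}\Big)^{b_p}\det\mc M_p(s)\Big]^{(-1)^p}.
\end{equation}
The factors are non-zero for small $s>0$ by Corollary \ref{functq}.

\begin{lem}\label{sphere}
As $s\to0^+$, $\det J_p(n-p-s)$ is asymptotic to a positive multiple of $s^{(-1)^p}$, and
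\[\prod_{p=0}^m(\det J_p(n-p-s))^{(-1)^p}\sim(2\pi s)^{m+1}.\]
\end{lem}
\textsl{Proof}: We apply the above to the trivial group. Let $1\leq p\leq m$. By \eqref{multiplier}, the residue of $J_p$ at $\la=p$ takes values in closed forms, so $dJ_p(p+s)$ is holomorphic at $s=0$. The identity $dJ_p(p+s)J_p(n-p-s)=d$ then shows that $\ker L_p^0$ consists of closed forms. This also holds for $p=0$. Hence all the $E_p$ vanish, $W_p=0$ for $p\geq1$, and $W_0$ is the space of constants, on which $\mc M_0(0)=n!$.

We have $t_p=(-1)^p$, which gives the first assertion. The second follows from \eqref{telescope} and the identity
\begin{equation}\label{volume}
n!\,\vol(S^n)=(2\pi)^{m+1}\,n!!\,.
\end{equation}
\qed\\

\textsl{Proof of Theorem \ref{funct}}: By Corollary \ref{functq}, it suffices to show that $\mc Q=\chi$. Let $p\in\{m-1,m\}$. Then $p\geq n_0+1$, so $t_p=(-1)^pr\chi$. Also $p>\delta$, so $Z_p(p)/Z_p(n-p)$ is finite and non-zero. By Corollary \ref{functq} and Lemma \ref{sphere}, $|\det A_p(s)|$ is comparable to $s^{(-1)^pr\mc Q}$. By Proposition \ref{degen}, it is $O(s^{t_p})$. Therefore $(-1)^p(\mc Q-\chi)\geq0$. This holds for two consecutive values of $p$, so $\mc Q=\chi$.
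\qed

\subsection{The leading term at zero}
We can now state the formula that holds for all $\Gamma$ and $\rho$. Recall the Gram determinants $G_p$ of Lemma \ref{boundary}.

\begin{theo}\label{general}
For every torsion free convex co-compact group $\Gamma\subset SO_0(n_0+1,1)$ and every unitary $\rho$, as $s\to0^+$,
\[\zeta(s)=s^\nu\,\tau(\mathbf h)^2\prod_{p=0}^m\big(c_p^{-b_p}\,G_p\det\mc M_p(s)\big)^{(-1)^p}\,(1+o(1)).\]
\end{theo}
\textsl{Proof}: Each $Z_p$ is holomorphic and non-zero at $n-p>\delta$. By \eqref{factor}, Theorem \ref{funct} and Lemma \ref{sphere},
\[\zeta(s)\sim(2\pi s)^{-(m+1)r\chi}\prod_{p=0}^m(\det A_p(s))^{(-1)^p}.\]
It remains to substitute \eqref{telescope}, the identity $r\chi=\sum(-1)^pb_p$, and Lemma \ref{boundary}.
\qed\\

\textsl{Proof of Theorem \ref{main}}: We have $t_p-(-1)^pr\chi=\beta_p$. By Theorem \ref{funct}, Lemma \ref{sphere} and \eqref{rescale}, the function $s^{-\beta_p}Z_p(p+s)$ tends to a non-zero multiple of $\det\hat A_p(0)$ as $s\to0^+$. Thus $\ord_pZ_p\geq\beta_p$, with equality if and only if $\hat A_p(0)$ is invertible.

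For $\delta<p\leq m$ the order is $0$, so $\beta_p\leq0$. Since $\beta_m=0$ and $\beta_p+\beta_{p+1}=b_{p+1}\geq0$, all these $\beta_p$ vanish, and equality holds.

Suppose now that all the $\hat A_p(0)$ are invertible. Then all the $E_p$ vanish and $W_p=\ker\Delta_p$. The operator $d^*Q_pd=L_{p-1}$ is invertible on coexact forms, so each class has a unique representative with $d^*Q_p\varphi=0$. The operator $D$ preserves exact forms and is the identity on harmonic forms. By \eqref{closedblock}, the Schur complement $\mc M_p(0)$ is therefore the matrix of $c_pq_p$ in an $L^2$-orthonormal basis of harmonic forms. It is invertible, and
\[c_p^{-b_p}\,G_p\det\mc M_p(0)=R_p(\mathbf h).\]
Theorem \ref{general} gives the formula, and the error is $O(s)$ because $\zeta$ is meromorphic.

Finally, let $v\in V$ be invariant. Differentiating \eqref{lift} and using \eqref{defq} and \eqref{volume}, we obtain
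\[\cjg Q_0v,v\cjd=n|v|^2\int_{\mc F}\big((n-1)!+Pw\big)\,dv_0=(2\pi)^{m+1}n!!\,\mc Q\,|v|^2.\]
Since $\mc Q=\chi$, this gives $q_0(v,v)=\chi|v|^2$.
\qed\\

\textsl{Proof of Theorem \ref{fried}}: The values $Z_q^0(j)$ with $j>\delta$ are finite and non-zero by convergence of \eqref{selberg}. With the hypothesis and \eqref{factor}, this gives $\ord_pZ_p=0=\beta_p$ for all $p\leq m$. Theorem \ref{main} applies, with $\nu=0$ and no regulators.
\qed\\

\textsl{Proof of Corollary \ref{small}}: The limit set has Hausdorff dimension $\delta<1$, so it is totally disconnected. Hence $\Gamma$ is a free group, of rank at least $2$. In particular $\chi\neq0$ and $\nu=b_1$.

Equality holds in Theorem \ref{main} for $p\geq1$, so $\hat A_1(0)$ is invertible. By Theorem \ref{funct}, $S_1(\la)$ is invertible for $n/2\leq\la<n-1$. It is then positive, by the continuity argument of Lemma \ref{middle}. Hence $\hat A_1(0)$ is positive definite. So is its compression to exact forms, which gives $E_0=0$, and so is its Schur complement, which gives $q_1>0$.

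Finally, $\hat A_0(0)$ is the direct sum of $K_0$ on coexact forms and a non-zero multiple of the identity on invariant vectors, since $q_0=\chi|\cdot|^2$. It is invertible, so equality also holds for $p=0$ and Theorem \ref{main} applies.
\qed

\end{document}
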